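\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fc}{\mathfrak c}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fq}{\mathfrak q}
\newcommand{\B}{\mathfrak B}
\newcommand{\W}{\mathcal W}
\newcommand{\Wb}{\overline{\mathcal W}}
\newcommand{\V}{\mathcal V}
\newcommand{\U}{\mathcal U}
\newcommand{\cC}{\mathcal C}
\newcommand{\Y}{\mathcal Y}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Zhu}{Zhu}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
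\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[$\W$-algebras at positive integer levels]{Bershadsky--Polyakov algebras and their higher rank analogues at positive integer levels: realization and Kazhdan--Lusztig correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k\in\Z_{\ge0}$, and let $f\in sl_n$ be a nonzero nilpotent element whose set of Jordan block sizes is an interval $\{1,\dots,r\}$. We embed the simple algebra $\W_k(sl_n,f)$ in the tensor product $A$ of an integrable affine vertex algebra and a Heisenberg vertex algebra. We prove that its finitely generated weight modules form a rigid braided tensor category, equivalent to the Yetter--Drinfeld modules over an explicit Nichols algebra in the category of $A$-modules. We also construct a simple, $C_2$-cofinite, non-rational extension of $\W_k(sl_n,f)$. As an application, we determine the fusion rules of the Bershadsky--Polyakov algebra, and of every minimal $\W$-algebra of $sl_n$ with $n\ge3$, at all levels $k\in\Z_{\ge0}$.
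\end{abstract}
\maketitle

\section{Introduction}

Modules for a simple affine $\W$-algebra $\W_k(\g,f)$ are usually studied by applying quantum Hamiltonian reduction to modules for $L_k(\g)$. For $k\in\Z_{\ge0}$ and $f\neq0$ this gives nothing, because the reduction of $L_k(\g)$ vanishes.

The first example beyond the Virasoro algebra is the Bershadsky--Polyakov algebra $\W_k(sl_3,f_\theta)$. D.~Adamovi\'c and A.~Kontrec \cite{AK1,AK2} classified its irreducible ordinary modules at these levels: the highest weights fill $k+2$ plane curves. Their work leaves two problems open.

\subsection*{A. Realization at all levels $k\in\Z_{\ge0}$}
The realization of \cite{AKR} does not descend to the simple quotient at these levels. Realizations were found for $k=0$ in \cite{AK1}, and for $k=1$ in \cite{AK2} through a duality with $L_{-5/4}(osp(1|2))$. Both are specific to their level.

\subsection*{B. Fusion rules and the tensor category}
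This problem is raised in \cite{AK2}. A general prediction of T.~Creutzig, S.~Lentner and M.~Rupert \cite[Section 1.2.2]{CLR} is that modules for a kernel of screening operators are Yetter--Drinfeld modules over a Nichols algebra. Such logarithmic Kazhdan--Lusztig correspondences are known for the singlet and triplet algebras \cite{CLR} and for admissible affine $sl_2$ \cite{CL}; see \cite{Le} for conditional results in higher rank. For $k=0,1$, cosets and extensions relate $\W_k(sl_3,f_\theta)$ to these examples. We know of no earlier result on the fusion rules for general $k\in\Z_{\ge0}$.

\medskip

We solve both problems for a family of $\W$-algebras of arbitrary rank. Throughout the paper we fix integers
\[
a_1>a_2>\dots>a_r\ge1,\quad r\ge2,\quad n=\textstyle\sum_i a_i,\quad k\in\Z_{\ge0},\quad p=k+n .
\]
Let $f\in sl_n$ be nilpotent, with Jordan type the transpose of $(a_1,\dots,a_r)$. The strict inequalities say that $f$ has Jordan blocks of every size $1,\dots,r$. The minimal nilpotent corresponds to $(n-1,1)$. Put $\W=\W_k(sl_n,f)$ and
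\[
A=L_{p-a_1}(sl_{a_1})\otimes\dots\otimes L_{p-a_r}(sl_{a_r})\otimes M(1),
\]
where $M(1)$ is the Heisenberg vertex algebra of rank $r-1$. Let $\cC$ be the semisimple braided category of finite direct sums of irreducible $A$-modules. It contains the object $X=X_1\oplus\dots\oplus X_{r-1}$ spanned by the modules of the screening currents (Section \ref{standard}).

\subsection*{Realization and a $C_2$-cofinite extension}

\begin{theorem}\label{main1}
\begin{itemize}
\item[(i)] The Miura map induces an embedding $\W\hookrightarrow A$. Its image is the kernel of a homomorphism of $\W$-modules $A\to X$.
\item[(ii)] The sum of the spectral flows of $\W$ along a suitable lattice of rank $r-1$ is a simple, $C_2$-cofinite, non-rational vertex operator algebra.
\end{itemize}
\end{theorem}

\subsection*{Kazhdan--Lusztig correspondence and fusion rules}
Let $\U$ be the category of finitely generated grading-restricted generalized $\W$-modules on which the Heisenberg zero modes act semisimply.

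\begin{theorem}\label{main2}
The category $\U$ is a rigid braided tensor category whose objects have finite length. The Nichols algebra $\B=\B(X)$ has finite length, and there is a braided tensor equivalence
\[
\U\simeq{}^{\B}_{\B}\mathcal{YD}(\cC).
\]
\end{theorem}

In the language of \cite{CL}, the right side is a quantum group with Cartan part $\cC$. One may think of it as quantum $sl_n$ at $q=e^{\pi i/p}$ with a semisimplified Levi subalgebra. The theorem embeds the fusion ring of $\W$ in the Verlinde ring of $A$. For minimal $f$ we compute the images of all irreducible modules (Theorem \ref{minimal}). Corollary \ref{BP} gives the Bershadsky--Polyakov case.

The proof has the following steps.
\begin{itemize}
\item Irreducible $A$-modules of generic charge stay irreducible over the universal $\W$-algebra. A Zariski density argument with spectral flow, adapted from \cite{AK2}, then shows that the image of the Miura map in $A$ is simple.
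\item The algebra $\W$ contains a cone of extremal vectors of $A$. These control the lowest conformal weights of spectral flows, which gives the finiteness statements.
\item Inserting an extremal vector into a three-point function shows that fusion with $A/\W$ strictly lowers the charge (Lemma \ref{key}). This replaces the usual computation of fusion rules by differential equations.
\item From this lemma we deduce rigidity, and an equivalence with the Yetter--Drinfeld modules over some Hopf algebra in $\cC$. Here we follow the general strategy of \cite{CLR,CMSY,CL}.
\item An estimate of conformal weights and a duality identify this Hopf algebra with $\B(X)$.
\end{itemize}

\subsection*{Related results and remaining cases}
The algebras in Theorem \ref{main1}(ii) are analogues of the triplet algebras \cite{AM}. Another lisse non-rational family at positive integer levels, the minimal $\W$-algebras of type $D$, is studied in \cite{ACKLS} by other methods. Tensor categories for $\W$-algebras at irrational levels are treated in \cite{CDN}. We do not treat the case where two of the $a_i$ coincide, which includes principal $f$. There $\W$ has fewer than $r-1$ central Heisenberg fields, and our use of spectral flow breaks down.

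\subsection*{Setup}
\begin{itemize}
\item A module is a grading-restricted generalized module, and $M'$ is its contragredient. The sum of the generalized $L(0)$-eigenspaces with real part at most $c$ is $M_{\le c}$.
\item The lowest conformal weight space of an irreducible module is its \emph{top}. The \emph{depth} of a vector is its conformal weight minus that of the top.
\item For a vertex operator algebra $V$ we put $R_V=V/C_2(V)$, and $\Zhu(V)$ is the Zhu algebra. The space $C_1(M)$ is spanned by the $w_{(-1)}m$ with $w$ of positive conformal weight.
\item The fusion product over $\W$ is $\boxtimes$, and the one over $A$ is $\otimes$.
\end{itemize}

\section{Preliminaries}

This section collects the general results that we use.

\subsection{Tensor products}
Let $V$ be a vertex operator algebra of CFT type.

\begin{theorem}[{\cite[Theorem 2.7]{McR}, \cite{ALSW}}]\label{HLZ}
Assume that the $C_1$-cofinite $V$-modules are closed under contragredients. Then they form an abelian braided monoidal category under the fusion product of Huang--Lepowsky--Zhang, and $\Hom(M\boxtimes N,V')\cong\Hom(M,N')$ naturally.
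\end{theorem}

In particular $-\boxtimes M$ is right exact, with right adjoint $[M,Z]=(M\boxtimes Z')'$. The next lemma is the argument of W.~Nahm \cite{Na}.

\begin{lemma}\label{nahm}
Let $\Y$ be a surjective intertwining operator of type $\binom{M_3}{M_1\,M_2}$. Let $M_i=E_i+C_1(M_i)$ for $i=1,2$, with $E_i$ graded. Then the coefficients of $\Y(E_1,z)E_2$ span $M_3$ modulo $C_1(M_3)$.
\end{lemma}
\begin{proof}
Work modulo $C_1(M_3)$. The Jacobi identity expresses $\Y(w_{(-1)}a,z)b$ through the $\Y(a,z)w_{(j)}b$, and $\Y(a,z)w_{(-1)}b$ through the $\Y(w_{(j)}a,z)b$, with $j\ge0$. Use induction on the sum of the conformal weights.
\end{proof}

\subsection{Extensions}\label{ext}
Let $\U$ be an abelian tensor category of finite length $V$-modules, closed under contragredients. Let $V\subset A$ be a conformal extension with $A\in\U$. Then $A$ is a commutative algebra in $\U$. Its modules in $\U$ form a monoidal category $\U_A$. The local modules form the braided category $\U_A^{loc}$ of vertex algebra modules for $A$ that lie in $\U$ \cite{CKM}. The functor $F=A\boxtimes-:\U\to\U_A$ is monoidal and left adjoint to restriction. For $N\in\U_A$ we have $F(M)\otimes N\cong M\boxtimes N$ as $V$-modules.

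\begin{proposition}[{\cite[Section 3]{CMSY}}]\label{cmsy}
If $A'$ is invertible in $\U_A$ and the simple objects of $\U_A$ are rigid, then $\U_A$ is rigid.
\end{proposition}

For $N\in\U_A$ and local $S$, the braiding descends to $c_{N,S}:N\otimes S\to S\otimes N$. The \emph{relative centre} $\mathcal Z$ consists of those objects $Z$ of the Drinfeld centre of $\U_A$ whose half-braiding with every local $S$ is $c_{Z,S}$. The functor $F$ lifts to a braided tensor functor $\Phi:\U\to\mathcal Z$ \cite[Section 3]{CLR}.

\subsection{Yetter--Drinfeld modules}\label{YD}
Let $(H,m,\Delta,\mathsf S)$ be a Hopf algebra in a rigid braided abelian category $\cC$. We use the following facts \cite{Be,HS,LW}.
\begin{itemize}
\item The centre of the category of $H$-modules, relative to $\cC$, is the category ${}^H_H\mathcal{YD}(\cC)$ of Yetter--Drinfeld modules.
\item In a Yetter--Drinfeld module, the $H$-submodule generated by a subcomodule is a Yetter--Drinfeld submodule.
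\item The forgetful functor to $H$-modules has an exact right adjoint $R$, with injective unit. As a comodule, $R(N)=H\otimes N$ is cofree.
\item If $H$ acts trivially on $Q$, its action on $\one\otimes Q\subset R(Q)$ is the endomorphism
\begin{equation}\label{theta}
\Theta_Q=(m\otimes1)(1\otimes\mathsf S\otimes1)(1\otimes c_{Q,H}c_{H,Q})(\Delta\otimes1)
\end{equation}
of $H\otimes Q$.
\end{itemize}
The \emph{Nichols algebra} $\B(X)$ is the unique connected graded Hopf algebra that is generated by $\B_1=X$ and has no primitives of degree at least $2$. Its component $\B_j$ is the image of the quantum symmetrizer on $X^{\otimes j}$. In particular $\Delta:\B_j\to\B_{j-1}\otimes X$ is injective for $j\ge1$.

\section{The algebra $\W^k(sl_n,f)$ and the Miura map}

\subsection{The grading}
Let $\g=sl_n$ and $(u,v)=\operatorname{tr}(uv)$. We identify the diagonal Cartan subalgebra $\h$ with $\h^*$. Write $\C^n=E_1\oplus\dots\oplus E_r$, where $E_i$ has basis $v_{i,1},\dots,v_{i,a_i}$, and order this basis lexicographically. We take $fv_{i,s}=v_{i+1,s}$, which is zero if $s>a_{i+1}$, with $a_{r+1}=0$. Let $h\in\h$ be the neutral element of the standard $sl_2$-triple of $f$.

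Let $x_0\in\h$ act on $E_i$ by $\mathrm{const}-i$. It defines an even good grading $\g=\bigoplus\g_j$. Put $\fl=\g_0=\fl'\oplus\fz$, where $\fl'=\bigoplus sl(E_i)$ and $\fz$ is the centre. For $\beta\in\h$ we write accordingly $\beta=\beta'+\bar\beta$. Let $\alpha_1,\dots,\alpha_{r-1}$ be the simple roots outside $\fl$, with $\alpha_i$ joining $E_i$ and $E_{i+1}$. For $\mu,\nu\in\fz$ we write $\nu\le\mu$ if $\mu-\nu\in\sum_i\mathbb R_{\ge0}\bar\alpha_i$.

Let $\fq=\fl^f$ and $\ft=\h^f$. Restriction to $E_1$ identifies $\fq\oplus\C1$ with a parabolic subalgebra of $gl(E_1)$ containing the lower triangular matrices. Let $\fc\subset\ft$ consist of the elements that act on all Jordan blocks of size $j$ by one scalar $c_j$, for each $j$. The trace of such an element on $E_i$ is $\sum_{j\ge i}(a_j-a_{j+1})c_j$. Since the $a_i$ are distinct,
\begin{equation}\label{cz}
\fc\longrightarrow\fz,\quad\gamma\mapsto\bar\gamma,\quad\text{is bijective.}
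\end{equation}
So the trace form identifies $\fc^*$ with $\fz$. A \emph{weight} means a $\fc$-weight, regarded as an element of $\fz$. A \emph{weight module} is a module on which $\fc$ acts semisimply.

\subsection{Known properties}
Let $\W^k=\W^k(\g,f)$, with the conformal vector $\omega$ defined by $x_0$. Let $\kappa$ be the form $p(\cdot,\cdot)-\frac12\mathrm{Kil}_{\fl}$ on $\fl$. It has level $p-a_i$ on $sl(E_i)$. Put
\[
\eta=x_0-\bar\rho/p\in\fz,\qquad\zeta=2x_0-h\in\fc .
\]
\begin{itemize}
\item[(W1)] $\W^k$ is of CFT type and finitely strongly generated, with weight one space $\fq$. We have $R_{\W^k}=\C[f+\g_{\ge0}]^{\exp\g_{>0}}\cong\C[\mathcal S_f]$, where $\mathcal S_f$ is the Slodowy slice. Its symplectic leaves are the components of its intersections with adjoint orbits. The algebra $\Zhu(\W^k)$ is the finite $W$-algebra \cite{KW,DK,Ar}.
\item[(W2)] The Miura map $\W^k\to V^\kappa(\fl)$ is the identity on $\fq$ and sends $\omega$ to $\omega_{sug}+\partial\eta$. On $R_{\W^k}$ it induces restriction to $f+\fl$. On Zhu algebras it induces the finite Miura map, up to a shift of $\fz$ \cite{KW,Ge}.
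\item[(W3)] Every finite-dimensional simple $\Zhu(\W^k)$-module is a subquotient of a finite-dimensional simple $\fl$-module \cite[Theorem 7.9 and its proof]{BK}.
\item[(W4)] The vertex algebra $\W^k$ does not depend on the good grading \cite{AKM}. The Dynkin grading has conformal vector $\omega^\circ=\omega-\frac12\partial\zeta$, for which the simple quotient $\W$ is self-contragredient \cite[Section 6]{AvE}.
\end{itemize}
Minus the transpose, taken for an $sl_2$-invariant form on each Jordan block, is an automorphism of $\g$ fixing the $sl_2$-triple. By (W4) it induces an automorphism $\tau$ of $\W$ with $\tau\omega^\circ=\omega^\circ$ and $\tau|_\fc=-1$.

\subsection{Standard modules and spectral flow}\label{standard}
The algebra $A$ is the simple quotient of $V^\kappa(\fl)$. We denote by $\Wb$ the image of $\W^k$ in $A$.

For $\lambda\in\h$ with $\lambda'$ dominant integral, let $Q(\lambda)$ be the irreducible $V^\kappa(\fl)$-module of highest weight $\lambda$. We call $\bar\lambda$ its \emph{charge}. Its weights lie in $\bar\lambda+\fz_\Q$, and its top has conformal weight
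\begin{equation}\label{Delta}
\Delta_\lambda=\frac{(\lambda,\lambda+2\rho)}{2p}-(\lambda,x_0).
\end{equation}
We call $Q(\lambda)$ \emph{standard} if it is an $A$-module, that is, if it is integrable over $\widehat{\fl'}$. The standard modules are the simple objects of the rigid category $\cC$, and charges add under $\otimes$. The $Q(\mu)$ with $\mu\in\fz$ are invertible, and $A'=Q(2p\eta)$. By integrability,
\begin{equation}\label{parab}
\text{a vector of depth $d$ in $Q(\mu)$, $\mu\in\fz$, has $\h$-weight }\mu+O(\sqrt d),
\end{equation}
uniformly in $\mu$. We put $X_i=Q(-\alpha_i)$. Its top is $\Hom(E_i,E_{i+1})$ and has conformal weight $1$.

Let $\gamma\in\fc$ have integer eigenvalues on $\g$. The spectral flow $\sigma^\gamma M$ is the twist of $M$ by Li's operator $\Delta(\gamma,z)$ \cite{Li}. It replaces
\begin{equation}\label{flow}
\beta(0)\ \text{by}\ \beta(0)+\kappa(\gamma,\beta),\qquad L(0)\ \text{by}\ L(0)+\gamma(0)+\tfrac12\kappa(\gamma,\gamma)-p(\eta,\gamma).
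\end{equation}
For $A$-modules one may also take $\gamma\in\h$. For a weight $\W$-module $M$, Li constructs a surjective intertwining operator of type $\binom{\sigma^\gamma M}{\sigma^\gamma\W\ M}$, and $\sigma^\gamma\W\boxtimes M\cong\sigma^\gamma M$. Changing the conformal vector by $\frac12\partial\zeta$ changes contragredients by $\sigma^\zeta$. So (W4) gives $\W'\cong\sigma^\zeta\W$, which is invertible.

\subsection{The lattice $\Gamma$}
For $1\le j<r$, let $\gamma^0_j\in\fc$ be the traceless part of the operator that acts on $v_{i,s}$ by
\[
a_j-a_{j+1}\ \ (s\le a_{j+1}),\qquad -a_{j+1}\ \ (a_{j+1}<s\le a_j),\qquad0\ \ (s>a_j).
\]
This operator is traceless on $E_i$ for $i\le j$ and scalar on $E_i$ for $i>j$. Hence $(\bar\gamma^0_j,\bar\alpha_i)=-(a_j-a_{j+1})\delta_{ij}$. Put $\gamma_j=\ell\gamma^0_j$, $\Gamma=\bigoplus\Z\gamma_j$ and $\Gamma_+=\sum\Z_{\ge0}\gamma_j$. Then for $\nu\in\fz$,
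\begin{equation}\label{cone}
\nu\le0\iff(\bar\gamma,\nu)\ge0\ \text{ for all }\gamma\in\Gamma_+ .
\end{equation}
Let $Q^\vee$ be the coroot lattice of $\fl'$, and put $\Lambda=2Q^\vee\oplus\bar\Gamma$. We choose the positive integer $\ell$ so that $\Gamma\subset\Lambda$, $\kappa(\Lambda,\Lambda)\subset2\Z$, and $\Delta_{p\bar\gamma}\in\Z_{>0}$ for $0\ne\gamma\in\Gamma$.

Then $A_\Gamma=\bigoplus_{\gamma\in\Gamma}Q(p\bar\gamma)$ is the tensor product of the affine factors of $A$ with a lattice vertex algebra. The extremal vectors $e^\beta$, $\beta\in Q^\vee$, of the affine factors also generate a lattice vertex algebra \cite{DL}. For $\beta\in\Lambda$ we thus have $e^\beta\in A_\Gamma$, with
\begin{equation}\label{vo}
Y(e^\beta,z)=T_\beta\exp\Big(\sum_{m>0}\frac{\beta(-m)}{m}z^m\Big)\exp\Big(-\sum_{m>0}\frac{\beta(m)}{m}z^{-m}\Big)z^{\beta(0)}.
\end{equation}
The translations $T_\beta$ form a representation of $\Lambda$ and commute with the nonzero modes of $\h$. Each $T_\beta$ is an isomorphism of $A$-modules $\sigma^\beta Q(p\bar\gamma)\to Q(p\bar\gamma+p\bar\beta)$. For $\beta\in2Q^\vee$, formula \eqref{vo} holds on every standard module, with $T_\beta$ invertible. We put
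\[
\V(\gamma)=T_\gamma\Wb\subset Q(p\bar\gamma),\qquad\V=\bigoplus_{\gamma\in\Gamma}\V(\gamma).
\]
Then $\V(\gamma)\cong\sigma^\gamma\Wb$. By \eqref{vo}, $\V$ is the subalgebra of $A_\Gamma$ generated by $\Wb$ and the $e^\gamma$, $\gamma\in\Gamma$.

\section{Realization of $\W_k(sl_n,f)$}

In this section we prove that $\Wb$ is simple.

\subsection{Modules of generic charge}

\begin{lemma}\label{generic}
Fix a dominant integral $\lambda'$ and $d\ge0$. For $\mu\in\fz$ outside a hypersurface, the algebra generated by the modes of $\W^k$ induces every linear map between any two of the spaces of depth $0,\dots,d$ in $Q(\lambda'+\mu)$.
\end{lemma}
\begin{proof}
Identify all the $Q(\lambda'+\mu)$ with $M=Q(\lambda')$. The field of $b\in\fl$ becomes $b(z)+(\mu,b)z^{-1}$. The required condition is then Zariski open in $\mu$, so we need only find one point where it holds.

Let $\mu\in\fz$ have centralizer $\fl$. Let $w$ be a strong generator of conformal weight $\Delta$. Its Miura image is a homogeneous polynomial $P_w$ of degree $\Delta$ in the currents, plus terms with derivatives, which have at most $\Delta-1$ factors. On $Q(\lambda'+t\mu)$ we therefore have, for some scalar $c(t)$,
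\[
t^{1-\Delta}\big(Y(w,z)-c(t)z^{-\Delta}\big)=z^{1-\Delta}\,dP_w(\mu)(z)+O(t^{-1}),
\]
where $dP_w(\mu)\in\fl$.

If $0\ne u\in\g_{>0}$, the component of highest degree of $[u,f+\mu]$ has positive degree. Hence $\fl\cap[\g_{>0},f+\mu]=0$. By (W1) and (W2), the $dP_w(\mu)$ span $\fl$. So every mode of $\fl$ on $M$ is a limit, as $t\to\infty$, of linear combinations of modes of $\W^k$. Since $M$ is irreducible, finitely many monomials in the modes of $\fl$ span the required spaces of linear maps. Their approximations still span for large $t$.
\end{proof}

Consider the hypersurfaces of Lemma \ref{generic} for all $\lambda'$ and $d$, and the hyperplanes $(\mu,\nu)=0$ with $0\neq\nu\in\fz_\Q$. Add their images under all maps $\mu\mapsto\pm\mu+\nu$, $\nu\in\fz_\Q$. We call $\mu$ \emph{generic} if it lies on none of these countably many hypersurfaces. If $\bar\lambda$ is generic, then $Q(\lambda)$ is irreducible over $\W^k$.

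\subsection{Extremal vectors}

\begin{lemma}\label{extremal}
\begin{itemize}
\item[(i)] For $\gamma\in\Gamma_+$ we have $e^{-\gamma'}\in\Wb$, and hence $e^{\bar\gamma}\in\V(\gamma)$.
\item[(ii)] Fix $d$. For all $\gamma\in\Gamma_+$ outside a hypersurface, $T_{-\gamma'}A_{\le d}\subset\Wb$.
\end{itemize}
\end{lemma}
\begin{proof}
The set of $\beta\in Q^\vee$ with $e^\beta\in\Wb$ is closed under addition. Let $s\le a_{j+1}<t\le a_j$. Let $y$ send $v_{i,s}$ to $v_{i,t}$ for $i\le j$ and kill the other basis vectors. Then $y\in\fq$. For $K=\sum_{i\le j}(p-a_i)$, integrability shows that $y(-1)^K\one$ is a nonzero multiple of $e^{\beta_{ts}}$, where $\beta_{ts}=\sum_{i\le j}(\epsilon_{i,t}-\epsilon_{i,s})$. Since $\sum_{s,t}\beta_{ts}=-(\gamma_j^0)'$, this proves (i).

By (i), $\V(\gamma)$ contains the top of $Q(p\bar\gamma)$. By Lemma \ref{generic} it then contains $T_{\bar\gamma}A_{\le d}$ for $\gamma$ outside a hypersurface. Apply $T_{-\gamma}$.
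\end{proof}

\subsection{The associated variety}

\begin{lemma}\label{variety}
Every homogeneous element of $R_{\Wb}$ of nonzero $\ft$-weight is nilpotent. Both $R_{\Wb}$ and $\Zhu(\Wb)$ are finitely generated modules over $S(\fc)$.
\end{lemma}
\begin{proof}
The first claim follows from \eqref{parab}. So the associated variety of $\Wb$, which is a union of symplectic leaves of $\mathcal S_f$, consists of elements commuting with $\ft$. Such an element is $x=\bigoplus_sx_s$, with one summand for each Jordan block of $f$. Each $x_s$ lies in a Kostant slice, so it is regular and is determined by its characteristic polynomial $P_s$.

An adjoint orbit contains only finitely many such elements. Hence every leaf in the associated variety is a point $x$. By transversality, $x$ and $f$ have centralizers of the same dimension:
\[
\sum_{s,t}\deg\gcd(P_s,P_t)=\sum_{s,t}\min(\deg P_s,\deg P_t).
\]
Thus $P_s$ divides $P_t$ whenever $\deg P_s\le\deg P_t$. All degrees $1,\dots,r$ occur. So there are $z_1,\dots,z_r\in\C$ such that $P_s=(u-z_1)\cdots(u-z_j)$ for every block of size $j$. If $(x,\fc)=0$, all sums $z_1+\dots+z_j$ vanish, and $x=f$.

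It follows that $R_{\Wb}/\fc R_{\Wb}$ is finite-dimensional, so the graded algebra $R_{\Wb}$ is finite over $S(\fc)$. Finally, $R_{\Wb}$ maps onto $\gr\Zhu(\Wb)$.
\end{proof}

\subsection{Simplicity}

\begin{theorem}\label{simple}
We have $\Wb=\W$. Every irreducible $\W$-module with generic weights is a standard module.
\end{theorem}
\begin{proof}
The algebra $\W$ is a quotient of $\Wb$.

\smallskip\noindent{\bf Claim 1.} Every $\beta\in\fz$ is a weight of an irreducible $\W$-module.

\smallskip
The module $\sigma^\gamma\W$, $\gamma\in\Gamma$, is a subquotient of $Q(p\bar\gamma)$. So its lowest conformal weight tends to infinity with $\gamma$. These modules are therefore pairwise non-isomorphic, since $\sigma^\gamma\W\cong\W$ implies $\sigma^{m\gamma}\W\cong\W$ for all $m$.

Take a weight vector in the top of $\sigma^\gamma\W$. Let $\beta$ and $d$ be its weight and conformal weight in $\W$. Comparing it with the vacuum in \eqref{flow} gives $d+(\beta,\gamma)\le0$. By \eqref{parab}, $\beta=O(|\gamma|)$. So its weight in $\sigma^\gamma\W$ is $O(|\gamma|)$, and it lies in a fixed lattice.

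By Lemma \ref{variety}, the dimension of $\Zhu(\W)\otimes_{S(\fc)}\C_\beta$ is bounded independently of $\beta$. Hence each weight occurs in the tops of a bounded number of irreducible modules. So for some $\varepsilon>0$, a ball of large radius $t$ contains at least $\varepsilon t^{r-1}$ lattice points that are weights of tops. A hypersurface contains only $O(t^{r-2})$ lattice points of this ball. The weights of tops are thus Zariski dense, and $\Zhu(\W)$ is a faithful $S(\fc)$-module. By Nakayama's lemma, $\Zhu(\W)\otimes_{S(\fc)}\C_\beta\ne0$ for all $\beta$. This proves Claim 1.

\smallskip\noindent{\bf Claim 2.} An irreducible $\W$-module $M$ with generic weights is isomorphic, over $\W^k$, to a standard module.

\smallskip
By (W3), the top of $M$ is a subquotient of the top of some $Q(\lambda)$. Then $\bar\lambda$ is generic, so $M\cong Q(\lambda)$. Let $y_i\in sl(E_i)$ be the root vector $v_{i,1}\mapsto v_{i,2}$, for those $i$ with $a_i\ge2$. Then $y=\sum y_i\in\fq$, and $y(-1)^m\one=0$ in $\Wb$ for large $m$. So $y(z)^m=0$ on $Q(\lambda)$. Separating $\h$-weights gives $y_i(z)^m=0$. Hence $V^{p-a_i}(sl_{a_i})$ acts through an integrable quotient, which must be $L_{p-a_i}(sl_{a_i})$. This proves Claim 2.

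\smallskip
By the two claims, $\Wb$ acts through $\W$ on some standard module. The simple algebra $A$ acts faithfully on this module, so $\Wb=\W$.
\end{proof}

\section{Finiteness properties}

In this section we prove that $\V$ is $C_2$-cofinite and that $\U$ is a tensor category.

\subsection{Spanning sets}
We use the conformal weight filtration, together with a straightening argument from \cite{FS}.

\begin{lemma}\label{span}
There is a constant $d_0$ with the following property. Let $M$ be a finitely generated $\W$-module, generated by $M_{\le d}$. Then:
\begin{itemize}
\item[(i)] $M=M_{\le d+d_0}+C_1(M)$.
\item[(ii)] For real $\gamma\in\fc$ and $c\in\mathbb R$, the generalized eigenspaces of $L(0)+\gamma(0)$ with real part at most $c$ have finite total dimension.
\end{itemize}
\end{lemma}
\begin{proof}
Let $G_mM$ be spanned by the vectors $w^1_{(j_1)}\cdots w^s_{(j_s)}v$, where $v\in M_{\le d}$ and the conformal weights of the $w^i$ add up to at most $m$. By the commutator and normal ordering formulas, $\W$ induces commuting fields $w(z)$ on $\gr M$. The map $w\mapsto w(z)$ is an algebra homomorphism on $R_\W$. Modes that do not raise the conformal weight preserve $M_{\le d}$, so they vanish on $\gr M$. For $w$ of conformal weight $\Delta>0$ we thus have $w(z)=\sum_{j>0}w_{-j}z^{j-\Delta}$, where $w_{-j}$ raises the conformal weight by $j$. Choose finitely many strong generators $u$ which are weight vectors.

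(i) Divide $\gr M$ by the images of all $w_{-j}$ with $j\ge\Delta$. The quotient maps onto $\gr(M/C_1(M))$. On it every $w(z)$ is a Laurent polynomial, and the fields of $\fc$ vanish. By Lemma \ref{variety}, $u^s\in\fc R_\W$ for some $s$, so $u(z)^s=0$. The coefficients of $u(z)$ are therefore nilpotent, of order independent of $M$. So the quotient is spanned by a fixed finite set of monomials applied to $M_{\le d}$.

(ii) If $u$ has nonzero weight, then $u(z)^s=0$ on $\gr M$ for some $s$, by Lemma \ref{variety}. This expresses $u_{-j}^s$ through monomials $u_{-j_1}\cdots u_{-j_s}$ with the same $\sum j_i$ and larger $\sum j_i^2$. Hence $\gr M$ is spanned by monomials, applied to $M_{\le d}$, in which each mode of each such $u$ occurs fewer than $s$ times. The amount by which $u_{-j}$ raises $L(0)+\gamma(0)$ tends to infinity with $j$, and it equals $j$ if $u$ has weight zero. The claim follows.
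\end{proof}

\subsection{The extension $\V$}

\begin{lemma}\label{depth}
The top of $\V(\gamma)$ has depth $O(|\gamma|)$ in $Q(p\bar\gamma)$. Its conformal weight is $h_\gamma=\frac p2(\bar\gamma,\bar\gamma)+O(|\gamma|)$.
\end{lemma}
\begin{proof}
Let $\delta\in\Gamma_+$. The vector $\tau(e^{-\delta'})\in\W$ has conformal weight $\frac12\kappa(\delta',\delta')+O(|\delta|)$, and $\delta(0)$ acts on it by $\kappa(\delta',\delta')$. Note that $\kappa(\delta,\delta)=\kappa(\delta',\delta')+p(\bar\delta,\bar\delta)$. By \eqref{flow}, its conformal weight in $\sigma^{-\delta}\W$ is $\frac p2(\bar\delta,\bar\delta)+O(|\delta|)$. This proves the lemma for $\gamma=-\delta$.

Write a general $\gamma$ as $\epsilon-\delta$, with $\epsilon,\delta\in\Gamma_+$ of size $O(|\gamma|)$. Let $v\neq0$ lie in the top of $\V(-\delta)$. The lowest nonzero coefficient of $Y(e^{\bar\epsilon},z)v$ lies in $\V(\gamma)$ by Lemma \ref{extremal}. By \eqref{vo}, its depth is at most that of $v$.
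\end{proof}

\begin{theorem}\label{C2}
The vertex operator algebra $\V$ is simple and $C_2$-cofinite.
\end{theorem}
\begin{proof}
The $\V(\gamma)$ are pairwise non-isomorphic irreducible $\W$-modules. So a nonzero ideal contains some $e^\gamma$, and hence the vacuum.

Write $\gamma=\delta+\epsilon$ with $\delta,\epsilon\in\Gamma$ at bounded distance from $\gamma/2$. For large $\gamma$, Lemma \ref{depth} gives $h_\gamma\ge h_\delta+h_\epsilon+2d_0$. By Lemmas \ref{nahm} and \ref{span}, the $\W$-module $\V(\gamma)$ is spanned modulo $C_1(\V(\gamma))$ by vectors $a_{(j)}b$, where $a\in\V(\delta)_{\le h_\delta+d_0}$ and $b\in\V(\epsilon)_{\le h_\epsilon+d_0}$. Those with $j\ge0$ have conformal weight less than $h_\gamma$, so they vanish. Hence the image of $\V(\gamma)$ in $R_\V$ lies in the square of the augmentation ideal. Each of the finitely many remaining $\V(\gamma)$ is $C_1$-cofinite over $\W$. So $R_\V$ is finitely generated.

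Homogeneous elements of $\V(\gamma)$ with $\gamma\neq0$ are nilpotent in $R_\V$, because $h_{m\gamma}$ grows quadratically in $m$. Elements of $\fc$ are nilpotent, because they lie in the positive definite lattice vertex algebra generated by the $e^\gamma$, $\gamma\in\Gamma$. By Lemma \ref{variety}, the image of $\W$ in $R_\V$ is then finite-dimensional. Hence $\dim R_\V<\infty$.
\end{proof}

\subsection{Finite length}

\begin{proposition}\label{length}
For $\W$-modules, the conditions finitely generated, $C_1$-cofinite and of finite length are equivalent. Standard modules satisfy them.
\end{proposition}
\begin{proof}
By Lemma \ref{span}(i), it suffices to show that a finitely generated or standard module $M$ has finite length. The nilpotent parts of the operators $\gamma(0)$, $\gamma\in\fc$, are module endomorphisms. Filtering by the images of their products, we may assume that $M$ is a weight module.

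\smallskip\noindent{\bf Claim 3.} $\sum_{\gamma\in\Gamma}\dim(\sigma^\gamma M)_{\le c}<\infty$ for every $c$.

\smallskip
For standard $M$ this follows from \eqref{Delta}. Let $M$ be finitely generated. Each term is finite by Lemma \ref{span}(ii). Let $m_\gamma$ be the least real part of a conformal weight of $\sigma^\gamma M$, attained on a vector of weight $\beta$. This vector does not lie in $C_1(\sigma^\gamma M)$.

By Lemmas \ref{span} and \ref{depth}, $\V(\gamma)$ is spanned modulo $C_1$ by vectors of depth $O(|\gamma|)$ in $Q(p\bar\gamma)$. Apply Lemma \ref{nahm} to Li's intertwining operator, and use \eqref{parab}. This gives $\beta=p\bar\gamma+O(|\gamma|^{1/2})$. Choose $\delta\in\{\pm\gamma_j\}$ with $(\bar\gamma,\bar\delta)$ maximal. For large $\gamma$ we then have $|\bar\gamma-\bar\delta|<|\bar\gamma|$ and, by \eqref{flow},
\[
m_{\gamma-\delta}\le m_\gamma-\operatorname{Re}(\beta,\delta)+O(1)\le m_\gamma-1 .
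\]
Iterating until we reach a bounded set, we see that $m_\gamma\to\infty$. This proves Claim 3.

\smallskip
Let $L$ be an irreducible subquotient of $M$. Choose $\gamma$ so that the real part of the lowest conformal weight of $\sigma^\gamma L$ is minimal. Compare with $\gamma\pm\gamma_j$ in \eqref{flow}. This shows that the weights of the top of $\sigma^\gamma L$ have real part bounded independently of $L$. They also lie in finitely many cosets of a real lattice. By Lemma \ref{variety}, there are only finitely many possibilities for $\sigma^\gamma L$. So there is one $c$ such that every $L$ contributes to the sum in Claim 3. That sum bounds the length of $M$.
\end{proof}

So Theorem \ref{HLZ} applies to $\W$. Weight modules are closed under $\boxtimes$, because $\fc$ acts on intertwining operators by derivations. Thus $\U$ is a braided monoidal category, and it contains the standard modules. By Lemma \ref{span}(ii) it is stable under spectral flow and under the twist $\tau^*$. By \eqref{cz} and integrability, all of $\h$ acts semisimply on a local $A$-module in $\U$. Hence $\U_A^{loc}=\cC$.

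\section{Rigidity}

In this section we describe the modules with generic weights and deduce that $\U$ is rigid.

\subsection{Fusion with $A/\W$ lowers the charge}

\begin{lemma}\label{key}
Let $Q_2,Q_3$ be standard modules of generic charges $\mu_2,\mu_3$. If $\Hom_\W((A/\W)\boxtimes Q_2,Q_3)\ne0$, then $\mu_3<\mu_2$.
\end{lemma}
\begin{proof}
Let $\Y\ne0$ be an intertwining operator of $\W$-modules of type $\binom{Q_3}{A\ Q_2}$ that vanishes on $\W$. Both $Q_2$ and $Q_3'$ are generated over $\W$ by their tops. By the commutator formula,
\[
\langle u_3,\Y(a,1)u_2\rangle\ne0
\]
for some $a\in A$, some $u_2$ in the top of $Q_2$ and some $u_3$ in the top of $Q_3'$. We may assume that $a$ has conformal weight $d$, that $a$ and $u_2$ have $\h$-weights $\lambda_1$ and $\lambda_2$, and that $u_3$ is supported on the $\h$-weight $\lambda_3$. Conservation of $\fc$-weights gives
\begin{equation}\label{conserve}
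(\bar\gamma,\mu_3-\mu_2)=(\gamma',\lambda_1+\lambda_2-\lambda_3)\qquad(\gamma\in\fc).
\end{equation}

Take $\gamma\in\Gamma_+$ as in Lemma \ref{extremal}(ii). Since $e^{-\gamma'}\in\W$, the series
\[
\phi(z)=\big\langle u_3\circ T_{\gamma'},\,Y(e^{-\gamma'},z)\Y(a,1)u_2\big\rangle
\]
is the expansion at infinity of a rational function with poles only at $0$ and $1$. We apply \eqref{vo} at each of the three points.
\begin{itemize}
\item At infinity, $\phi(z)=z^{-(\gamma',\lambda_3)}\big(\langle u_3,\Y(a,1)u_2\rangle+O(z^{-1})\big)$. So $\phi$ is nonzero, of degree $-(\gamma',\lambda_3)$.
\item At $0$, the order of $\phi$ is at least $-(\gamma',\lambda_2)$.
\item At $1$, put $y=z-1$. Then $Y(e^{-\gamma'},y)a=y^{-(\gamma',\lambda_1)}\sum_jy^jT_{-\gamma'}b_j$ with $b_j\in A_{d+j}$. The terms with $j\le0$ lie in $\W$, so $\Y$ kills them. Hence the order of $\phi$ is greater than $-(\gamma',\lambda_1)$.
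\end{itemize}
The degree of $\phi$ is at least the sum of the two orders. By \eqref{conserve}, $(\bar\gamma,\mu_3-\mu_2)>0$. This holds for all $\gamma\in\Gamma_+$ outside a hypersurface, and the rays through such $\gamma$ are dense in the cone spanned by $\Gamma_+$. Now use \eqref{cone}.
\end{proof}

\subsection{Generic blocks}
The category $\U$ is the direct sum of the subcategories $\U[\mu]$ of modules with weights in $\mu+\fz_\Q$. Let $\mu$ be generic. By Theorem \ref{simple}, the simple objects of $\U[\mu]$ are standard. By \eqref{Delta}, two of them with different charges have conformal weights that are not congruent modulo $\Q$. So every $M\in\U[\mu]$ splits canonically as $M=\bigoplus_\nu M^\nu$, where all composition factors of $M^\nu$ have charge $\nu$.

\begin{proposition}\label{blocks}
Let $\mu$ be generic.
\begin{itemize}
\item[(i)] If $N\in\U_A$ lies in $\U[\mu]$, then $N^{\le\nu}$ and $N^{<\nu}$ are $A$-submodules, and $N^{\le\nu}/N^{<\nu}\in\cC$.
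\item[(ii)] $\U[\mu]$ is semisimple, and distinct standard modules in it are non-isomorphic over $\W$.
\end{itemize}
\end{proposition}
\begin{proof}
By Lemma \ref{key} and right exactness,
\begin{equation}\label{lower}
(A/\W)\boxtimes M^\nu\ \text{ has only charges}<\nu .
\end{equation}
So $A\boxtimes M^\nu$ has only charges $\le\nu$, and $N^{\le\nu}$, $N^{<\nu}$ are submodules. Let $K$ be their quotient. The action $A\boxtimes K\to K$ and its composite with the monodromy agree on $\W\boxtimes K$. Their difference factors through $(A/\W)\boxtimes K$, so it vanishes by \eqref{lower}. Thus $K$ is local, which proves (i).

By (i), every such $N$ is semisimple over $\W$. Since $A'$ maps onto $\W'$, each $M\in\U[\mu]$ is a quotient of the $A$-module $A'\boxtimes\sigma^{-\zeta}M$. So $M$ is semisimple. Finally, let $g$ be a $\W$-isomorphism between standard modules in $\U[\mu]$. They have the same charge. The intertwining operator $Y(a,z)g-gY(a,z)$ vanishes for $a\in\W$, so it is zero by Lemma \ref{key}.
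\end{proof}

\begin{corollary}\label{UA}
The simple objects of $\U_A$ are the standard modules. If $Q_1,Q_2$ are standard of charges $\mu_1,\mu_2$, then $\Ext^1_{\U_A}(Q_1,Q_2)=0$ unless $\mu_2<\mu_1$. The category $\U_A$ is rigid.
\end{corollary}
\begin{proof}
Tensoring with a suitable invertible $Q(\mu)$ makes all weights of a given object of $\U_A$ generic. Then Proposition \ref{blocks}(i) gives the first two claims. The last follows from Proposition \ref{cmsy}.
\end{proof}

\subsection{Proof of rigidity}

\begin{theorem}\label{rigid}
The category $\U$ is rigid, and $F$ is exact and faithful.
\end{theorem}
\begin{proof}
Consider the canonical maps $d_{Y,M,Z}:Y\boxtimes[M,Z]\to[M,Y\boxtimes Z]$. An object $M$ is rigid if and only if $d_{M,M,\W}$ is an isomorphism.

\smallskip\noindent{\bf Claim 4.} $d_{Y,M,N}$ is an isomorphism if $N\in\U_A$.

\smallskip
For $K\in\U$ we have
\[
\Hom_\W(K\boxtimes M,N)=\Hom_A(FK\otimes FM,N)=\Hom_\W(K,N\otimes(FM)^*).
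\]
So $[M,N]=N\otimes(FM)^*$. Also $Y\boxtimes N=FY\otimes N$. Under these identifications $d_{Y,M,N}$ is the associativity isomorphism of $\U_A$.

\smallskip\noindent{\bf Claim 5.} For generic $\mu$, the module $P=Q(\mu)$ is rigid in $\U$.

\smallskip
Put $P^\vee=[P,\W]$ and $J=P\boxtimes P^\vee$. The evaluation $P^\vee\boxtimes P\to\W$ is nonzero, so it is onto, since $\W$ is simple. Hence $J\boxtimes P\to P$ is onto. It splits, because $P$ is projective by Proposition \ref{blocks}(ii). By Claim 4, the composite
\[
J\boxtimes[P,P]\longrightarrow[P,J\boxtimes P]\longrightarrow[P,P]
\]
is onto. This composite factors through $d_{P,P,\W}:J\to[P,P]$, by means of the composition map $P^\vee\boxtimes[P,P]\to P^\vee$. So $d_{P,P,\W}$ is onto. Now $[P,P]=(P\boxtimes P')'$ and $P'\cong P^\vee\boxtimes\W'$, with $\W'$ invertible. So $J$ and $[P,P]$ have the same length, and Claim 5 follows.

\smallskip
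The functor $-\boxtimes P\cong F(-)\otimes P$ is now exact. It is faithful because $P^\vee\boxtimes P$ maps onto $\W$. Since $P$ is invertible in $\U_A$, the functor $F$ is exact and faithful. Since $\otimes$ is exact, so is $\boxtimes$.

In particular there is an exact sequence $0\to\W\to A\to A\boxtimes(A/\W)$. The source and target of $d_{M,M,Z}$ are left exact in $Z$. By Claim 4 the map is an isomorphism for the last two terms of the sequence. Hence it is one for $Z=\W$.
\end{proof}

\section{The Kazhdan--Lusztig correspondence}

In this section we complete the proofs of Theorems \ref{main1} and \ref{main2}.

\subsection{The Hopf algebra $H$}
Extend $\le$ to a total order on the additive group $\fz$. By Corollary \ref{UA}, every object of $\U_A$ has a canonical increasing filtration by charge, with quotients in $\cC$. The functor $\gr:\U_A\to\cC$ is exact and faithful, and it is the identity on $\cC$. It is monoidal, since $\otimes$ is exact and charges add (cf.\ \cite[Section 4]{CLR}).

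By Proposition \ref{blocks}, an object $N\in\U_A$ with generic weights is isomorphic to $\gr N$ over $\W$. For a standard module $Q$ of generic charge this gives
\begin{equation}\label{adj}
\Hom_A(FQ,N)=\Hom_\W(Q,N)=\Hom_\cC(Q,\gr N)\qquad(N\in\U_A),
\end{equation}
\begin{equation}\label{probe}
M\boxtimes Q\cong\gr F(M)\otimes Q\quad\text{over }\W\qquad(M\in\U[0]).
\end{equation}

\begin{proposition}\label{hopf}
There is a Hopf algebra $H\in\cC$ such that $\gr$ identifies $\U_A$ with the $H$-modules in $\cC$, and $\mathcal Z$ with ${}^H_H\mathcal{YD}(\cC)$. We have $H=\one\oplus H_+$, where all charges of $H_+$ are $<0$.
\end{proposition}
\begin{proof}
By \eqref{adj} and tensoring with invertible objects, $\gr$ has a left adjoint. Being exact and faithful, it is monadic. The monad is a Hopf monad because both categories are rigid. The inclusion $\cC\subset\U_A$ gives it an augmentation. By \cite[Theorem 5.17]{BLV}, an augmented Hopf monad is $H\otimes-$ for a Hopf algebra $H$ in the Drinfeld centre of $\cC$.

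By naturality in $N$, we have $\gr c_{N,S}=c_{\gr N,S}$ for $S\in\cC$. So $c_{H,S}$ is $H$-linear for the regular action on $H$. Composing with the unit of $H$ shows that the half-braiding of $H$ is $c_{H,S}$. Thus $H$ is a Hopf algebra in $\cC$, and Section \ref{YD} applies. Finally, for $Q$ of generic charge, \eqref{adj} says that $FQ$ is the free module $H\otimes Q$. The claim on charges then follows from \eqref{lower}.
\end{proof}

The coaction on a Yetter--Drinfeld module can only raise charges. So a component of maximal charge is coinvariant.

\begin{theorem}\label{equiv}
The functor $\Phi:\U\to{}^H_H\mathcal{YD}(\cC)$ is an equivalence, and $\Phi(N)\cong R(N)$ for $N\in\U_A$.
\end{theorem}
\begin{proof}
Let $\psi_N:\Phi(N)\to R(N)$ be adjoint to the action $F(N)\to N$. First let $N=P=Q(\mu)$ with $\mu$ generic. Then $\Phi(P)$ is freely generated over $H$ by its coinvariant component $P$. So $\psi_P=\Theta_P$.

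The monodromy of $Q(\mu)$ with the component of $H$ of charge $\nu$ is the scalar $e^{2\pi i(\mu,\nu)/p}$. So $\Theta_{Q(\mu)}$ is a holomorphic function of $\mu$ with values in the finite-dimensional algebra $\operatorname{End}_\cC(H)$. For $\mu=-itx_0$ and $t\to+\infty$, the scalars with $\nu<0$ tend to zero. By \eqref{theta}, $\Theta_{Q(\mu)}$ tends to the identity. Hence we can fix a generic $\mu$ for which $\psi_P$ is an isomorphism.

For $M\in\U$ and $Z\in\mathcal Z$ we now get
\[
\Hom_{\mathcal Z}(Z,\Phi(M\boxtimes P))=\Hom_{\mathcal Z}(\Phi(M^*)\otimes Z,R(P))=\Hom_A(Z,FM\otimes P).
\]
This says that $\psi_N$ is an isomorphism for $N=FM\otimes P$. Every object of $\U_A$ has a presentation by objects of this form. Since $\Phi$ and $R$ are exact, $\psi_N$ is always an isomorphism.

It follows that $\Hom_{\mathcal Z}(\Phi M,\Phi N)=\Hom_A(FM,N)=\Hom_\W(M,N)$ for $N\in\U_A$. Every object of $\U$ is the kernel of a $\W$-map between $A$-modules, so $\Phi$ is fully faithful. Every object of $\mathcal Z$ is the kernel of a map $R(N_0)\to R(N_1)$, so $\Phi$ is essentially surjective.
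\end{proof}

\subsection{Generators of $H$}

\begin{proposition}\label{gens}
We have $H_+/H_+^2\cong X$.
\end{proposition}
\begin{proof}
For $S=Q(\lambda)$ standard,
\[
\Hom_\cC(H_+/H_+^2,S)=\Ext^1_{\U_A}(A,S)\hookrightarrow\Ext^1_\U(\W,S).
\]
The last map is pullback along $\W\to A$, and it is injective because $A=F(\W)$. Assume that the left side is nonzero, so that $\bar\lambda<0$.

In a nonsplit extension of $\W$ by $S$, lift the vacuum to a vector $v$ of generalized conformal weight $0$ and generalized $\ft$-weight $0$. Then $L(-1)v\in S$ is nonzero, since a vacuum-like vector would split the extension. So $S$ contains a vector of conformal weight $1$ whose $\h$-weight $(\lambda_{i,s})$ vanishes on $\ft$. This means $\sum_i\lambda_{i,s}=0$ for every $s$. For fixed $i$, the $\lambda_{i,s}$ are congruent modulo $\Z$. Taking blocks of sizes $1,2,\dots,r$ in turn, we find that all $\lambda_{i,s}$ are integers.

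Thus $\lambda$ lies in the root lattice, and $\bar\lambda=-\sum m_i\bar\alpha_i$ with $m_i\in\Z_{\ge0}$ not all zero. Since $(\bar\alpha_i,\bar\rho)=(a_i+a_{i+1})/2$, we have
\[
1\ge\Delta_\lambda=\frac{(\lambda,\lambda+2\rho')}{2p}+\sum_im_i\Big(1-\frac{a_i+a_{i+1}}{2p}\Big).
\]
The first term is positive, and each bracket is at least $\frac12$ because $p\ge n$. Hence $\bar\lambda=-\bar\alpha_i$ for some $i$. Among the $\fl$-dominant elements of the root lattice with this charge, the minuscule weight $-\alpha_i$ is the unique minimizer of $\Delta_\lambda$. As $\Delta_{-\alpha_i}=1$, we get $S=X_i$.

The module $X_i$ has no vectors of conformal weight $0$, so $v$ is unique and $\fq$-invariant. Therefore $v\mapsto L(-1)v$ embeds $\Ext^1_\U(\W,X_i)$ in $\Hom_\fq(E_i,E_{i+1})=\C f$. So each $X_i$ occurs at most once in $H_+/H_+^2$, and nothing else occurs.

It remains to show that each $X_i$ occurs. The object $\Phi(A')=H\otimes Q(2p\eta)$ maps onto $\Phi(\W')=\Phi(\sigma^\zeta\W)$. The latter has charge $p\bar\zeta$ by \eqref{probe} and \eqref{flow}. So $H$ has a component of charge
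\[
p\bar\zeta-2p\eta=2\bar\rho-p\bar h=-\sum_{i<j}a_j(p-a_i)(\bar\alpha_i+\dots+\bar\alpha_{j-1}).
\]
Every $\bar\alpha_i$ appears here with a nonzero coefficient. So no $X_i$ can be missing from the generators.
\end{proof}

Define the \emph{degree} of a charge $\nu$ to be $-(\nu,x_0)$. Then $H$ is a connected graded Hopf algebra generated by $H_1=X$.

\subsection{Proof of Theorem \ref{main2}}
Let $D(M)=\tau^*(M^*)$. This is an exact anti-equivalence of $\U$.

\begin{lemma}\label{dual}
For $M\in\U[0]$, the objects $\Phi(M)$ and $\Phi(DM)$ have the same set of charges.
\end{lemma}
\begin{proof}
Put $\nu_0=2p\eta-p\bar\zeta$. The $\omega^\circ$-weights of a standard module $Q$ of charge $\mu$ are congruent to $(\mu,\mu-\nu_0)/2p$ modulo $\Q$. Let $\mu$ be generic. By Theorem \ref{simple}, $\tau^*Q$ is standard, of charge $\nu-\mu$ for some $\nu\in\fz_\Q$. Since $\tau$ fixes $\omega^\circ$, we get $(\mu,\nu-\nu_0)\in\Q$. Hence $\nu=\nu_0$.

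Now apply \eqref{probe} to both sides of $\tau^*(M\boxtimes Q)\cong\tau^*M\boxtimes\tau^*Q$. This shows that $\tau^*$ changes the signs of the charges of $\Phi(M)$. So does $M\mapsto M^*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
It remains to show that $H$ has no primitives of degree $d\ge2$. We identify $\U$ with $\mathcal Z$. Such primitives would be coinvariant in $Z=R(\one)/\one$. They would generate a nonzero subobject $K\subset Z$ lying in degrees at least $d$.

Every nonzero subcomodule of $R(\one)=H$ contains $\one$. So $DR(\one)$ has a unique maximal subobject, namely $DZ$, with quotient $\one$. By Lemma \ref{dual}, $DZ$ lies in positive degrees. The component of degree zero of $DR(\one)$ is therefore a coinvariant copy of $\one$. The $H$-submodule that it generates is a subobject not contained in $DZ$, so it is all of $DR(\one)$. Hence $DZ=H_+\cdot\one$, which is generated over $H$ in degree one. But $DK$ is a nonzero quotient of $DZ$ lying in degrees at least $2$. This is a contradiction, so $H\cong\B(X)$.
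\end{proof}

\subsection{Consequences}
For $M\in\U$, let $\ch M$ be the class of $\Phi(M)$ in the Grothendieck ring $K(\cC)$.

\begin{corollary}\label{fusion}
\begin{itemize}
\item[(i)] Each standard module $Q(\lambda)$ has an irreducible socle $\mathcal L(\lambda)$, and $\Phi(\mathcal L(\lambda))=\operatorname{Im}\Theta_{Q(\lambda)}$. Every irreducible $\W$-module is isomorphic to exactly one $\mathcal L(\lambda)$.
\item[(ii)] The map $\ch:K(\U)\to K(\cC)$ is an injective ring homomorphism.
\item[(iii)] For standard $Q_1,Q_2$, the module $Q_1\boxtimes Q_2$ has a filtration whose quotients are the simple summands of $\B\otimes Q_1\otimes Q_2\in\cC$.
\item[(iv)] A standard module that is irreducible over $\W$ is projective in $\U$.
\end{itemize}
\end{corollary}
\begin{proof}
Every nonzero subcomodule of $R(Q)$ contains $\one\otimes Q$. So the socle of $R(Q)$ is simple and equals $\operatorname{Im}\Theta_Q$. It is the sum of $Q$ and of terms of lower charge. A simple Yetter--Drinfeld module has some standard quotient $Q$ as an $H$-module, so it embeds in $R(Q)$. This proves (i), and (ii) follows by triangularity. Part (iii) follows from $Q_1\boxtimes Q_2\cong F(Q_1)\otimes Q_2$.

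If $Q$ is irreducible, then $\Theta_Q$ is bijective, so $FQ$ is a free $H$-module. It is then a summand of $F(P^\vee\boxtimes P\boxtimes Q)$, with $P$ as in Claim 5. By rigidity, the latter is projective over $\W$. Finally, $Q$ is a summand of $FQ$ over $\W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
The embedding is Theorem \ref{simple}. The projection $R(\one)=\B\to X$ is $H$-linear, because $H_+$ kills $\one\subset R(\one)$. It gives a morphism $R(\one)\to R(X)$, that is, a $\W$-map $A\to X$. Its components are $\Delta:\B_j\to\B_{j-1}\otimes X$, so its kernel is $\W$.

By Corollary \ref{fusion}(i), $\W$ is not a direct summand of $A$. Hence $\V$ is not a direct summand of the $\V$-module $A_\Gamma$, and $\V$ is not rational. The rest is Theorem \ref{C2}.
\end{proof}

\section{Fusion rules for minimal $\W$-algebras}

In this section $n\ge3$ and $(a_1,a_2)=(n-1,1)$, so that $A=L_{k+1}(sl_{n-1})\otimes M(1)$.

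\subsection{Characters of irreducible modules}
Put $\beta_b=\epsilon_b-\epsilon_n$ for $1\le b<n$, and $\alpha=\beta_{n-1}$. Then $X=Q(-\alpha)$. By Corollary \ref{fusion}(ii), the next theorem determines the composition factors of every fusion product in terms of the fusion rules of $L_{k+1}(sl_{n-1})$.

\begin{theorem}\label{minimal}
We have $\B=\bigoplus_{j=0}^{k+1}Q(-j\alpha)$. The character $\ch\mathcal L(\lambda)$ is the sum of those summands $Q(\lambda-\sum_bj_b\beta_b)$ of $\B\otimes Q(\lambda)$ for which
\[
(\lambda+\rho,\beta_b)\notin\{1,\dots,j_b\}+p\Z\quad\text{for all }b.
\]
\end{theorem}
\begin{proof}
Put $\xi=e^{2\pi i/p}$. The product $X\otimes Q(\lambda)$ is the sum of those $Q(\lambda-\beta_b)$ that are standard. By \eqref{Delta}, the monodromy acts on this summand by
\begin{equation}\label{mono}
\xi^{1-(\lambda+\rho,\beta_b)} .
\end{equation}
On a summand $Q(\nu)$ of $X\otimes X$, the braiding is $e^{\pi i(\Delta_\nu-2)}$ times the flip of the tops. This is $\xi$ on the symmetric square and $-1$ on the exterior square. So the braidings $c_s$ on $X^{\otimes j}$ generate a quotient of the Hecke algebra with parameter $\xi$, which is semisimple for $j<p$.

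For $j<p$, the quantum symmetrizer is $[j]_\xi!\,\pi_j$, where $\pi_j$ is the idempotent on which all $c_s$ act by $\xi$. Within $X\otimes\operatorname{Im}\pi_{j-1}$, its image is the eigenspace of the monodromy for $\xi^{2j-2}$. By \eqref{mono} and induction, this image is $Q(-j\alpha)$ for $j\le k+1$, and zero for $j=k+2<p$. This determines $\B$.

Identify $\B_j$ with $\operatorname{Im}\pi_j$. Then the product is $\pi_j$, and $\Delta:\B_j\to\B_{j-l}\otimes\B_l$ is $\binom jl_\xi$ times the inclusion. The antipode acts on $\B_l$ by $(-1)^l\xi^{l(l-1)/2}$.

Number the factors $X$ of $X^{\otimes j}\otimes Q(\lambda)$ from the right. Let $Y_s$ be $\xi^{1-s}$ times the monodromy of the $s$-th factor with everything to its right. The $Y_s$ commute, $Y_{s+1}=\xi^{-1}c_sY_sc_s$, and $c_s$ commutes with $Y_t$ for $t\ne s,s+1$. On $\B_l\otimes Q(\lambda)$, the product $Y_1\cdots Y_l$ is $\xi^{l(l-1)/2}$ times the monodromy. So on $\B_j\otimes Q(\lambda)$, formula \eqref{theta} becomes
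\[
\Theta_{Q(\lambda)}=\sum_{l=0}^j(-1)^l\binom jl_\xi\pi_jY_1\cdots Y_l\pi_j=\pi_j\prod_{s=1}^j(1-Y_s)\,\pi_j .
\]
The second equality holds because replacing an index $s$ by an unused index $s+1$ in $\pi_jY_{s_1}\cdots Y_{s_l}\pi_j$ multiplies it by $\xi$.

Since $(\beta_b,\beta_c)=1+\delta_{bc}$, formula \eqref{mono} shows that $\prod_s(1-Y_s)$ acts on every summand $Q(\lambda-\sum_bj_b\beta_b)$ by the scalar
\[
\prod_b\prod_{s=1}^{j_b}\big(1-\xi^{s-(\lambda+\rho,\beta_b)}\big).
\]
The theorem now follows from Corollary \ref{fusion}(i).
\end{proof}

\subsection{The Bershadsky--Polyakov algebra}
Let $n=3$. Then $\omega$ is the conformal vector $\overline\omega$ of \cite{AK2}, and $\zeta=J$. Let $\mathsf e,\mathsf h,\mathsf f$ be the currents of $L_{k+1}(sl_2)$. Let $\mathsf b=\bar J$, so that $\mathsf b(z)\mathsf b(w)\sim\frac{k+3}6(z-w)^{-2}$. The Miura map (cf.\ \cite{dBT}) is
\begin{equation}\label{miura}
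G^+=\mathsf e,\qquad J=\tfrac12\mathsf h+\mathsf b,\qquad G^-=\,:\!(3\mathsf b+\tfrac12\mathsf h)\mathsf f\!:+(k+2)\partial\mathsf f .
\end{equation}
For $0\le m\le k+1$ and $t\in\C$, let $Q(m,t)$ be the standard module with $sl_2$-weight $m$ on which $\mathsf b(0)=t$. Let $\mathcal L(m,t)$ be its socle. For $u\in\Z$, let $\langle u\rangle\in\{0,\dots,k+2\}$ be its residue modulo $k+3$. Put $\langle u\rangle=\infty$ for $u\notin\Z$. Let $N_{mm'}^l$ be the fusion coefficients of $L_{k+1}(sl_2)$.

\begin{corollary}\label{BP}
For every $k\in\Z_{\ge0}$, formulas \eqref{miura} embed $\W_k(sl_3,f_\theta)$ in $L_{k+1}(sl_2)\otimes M(1)$. Its irreducible modules are the $\mathcal L(m,t)$. With $u=3t-\frac m2$,
\[
\ch\mathcal L(m,t)=\sum_{i=0}^{\min(m,\langle u+m+1\rangle)}\ \sum_{j=0}^{\min(k+1-m,\langle u\rangle)}\big[Q(m-i+j,\,t-\tfrac{i+j}2)\big].
\]
In particular, $Q(m,t)$ is irreducible if and only if $\langle u\rangle\in\{k+1-m,\,k+2,\,\infty\}$. If $3(t+t')-\frac{m+m'}2\notin\Z$, then
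\[
Q(m,t)\boxtimes Q(m',t')\cong\bigoplus_{l=0}^{k+1}\ \bigoplus_{i=0}^{l}\ \bigoplus_{j=0}^{k+1-l}N_{mm'}^l\,Q(l-i+j,\,t+t'-\tfrac{i+j}2).
\]
Otherwise the left side has a filtration with these quotients.
\end{corollary}
\begin{proof}
We have $(\lambda+\rho,\beta_2)=u+1$ and $(\lambda+\rho,\beta_1)=u+m+2$. By the $sl_2$ fusion rules, $\B\otimes Q(\lambda)$ is the sum of the $Q(\lambda-i\beta_1-j\beta_2)$ with $0\le i\le m$ and $0\le j\le k+1-m$. Apply Theorem \ref{minimal} and Corollary \ref{fusion}. Under the stated condition on $t+t'$, all quotients of the filtration are irreducible, hence projective.
\end{proof}

\begin{remark}
In the notation of \cite{AK2}, an irreducible $Q(m,t)$ is $L(x,y)$ with
\[
x=t-\frac m2,\qquad y=\frac{m(m+2)/4+3t^2-(2k+3)t}{k+3}.
\]
This parametrizes the curve $h_{m+1}(x,y)=0$. So the $k+2$ curves of \cite{AK2} correspond to the $k+2$ irreducible $L_{k+1}(sl_2)$-modules. For $k=1$, write $x$ in terms of the parameter $\lambda$ of \cite[Section 6]{AK2}. Our irreducibility criterion becomes $\lambda\notin\Z\cup(-\frac14+\Z)$ for $m=0$, and $\lambda\notin\frac18+\frac12\Z$ for $m=1$. These are the conditions obtained there from $L_{-5/4}(osp(1|2))$.
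\end{remark}

\begin{thebibliography}{ACKLS}

\bibitem[AK1]{AK1} D. Adamovi\'c, A. Kontrec, Classification of irreducible modules for Bershadsky--Polyakov algebra at certain levels, J. Algebra Appl. 20 (2021).

\bibitem[AK2]{AK2} D. Adamovi\'c, A. Kontrec, Bershadsky--Polyakov vertex algebras at positive integer levels and duality, arXiv:2011.10021.

\bibitem[AKR]{AKR} D. Adamovi\'c, K. Kawasetsu, D. Ridout, A realisation of the Bershadsky--Polyakov algebras and their relaxed modules, Lett. Math. Phys. 111 (2021).

\bibitem[AM]{AM} D. Adamovi\'c, A. Milas, On the triplet vertex algebra $\W(p)$, Adv. Math. 217 (2008).

\bibitem[ALSW]{ALSW} R. Allen, S. Lentner, C. Schweigert, S. Wood, Duality structures for module categories of vertex operator algebras and the Feigin Fuchs boson, arXiv:2107.05718.

\bibitem[Ar]{Ar} T. Arakawa, Associated varieties of modules over Kac--Moody algebras and $C_2$-cofiniteness of W-algebras, arXiv:1004.1554.

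\bibitem[ACKLS]{ACKLS} T. Arakawa, T. Creutzig, A. Kontrec, A. Linshaw, V. Sopin, Logarithmic minimal W-algebras of type D, arXiv:2612.15601.

\bibitem[AvE]{AvE} T. Arakawa, J. van Ekeren, Rationality and fusion rules of exceptional W-algebras, J. Eur. Math. Soc. 25 (2023).

\bibitem[AKM]{AKM} T. Arakawa, T. Kuwabara, F. Malikov, Localization of affine W-algebras, Comm. Math. Phys. 335 (2015).

\bibitem[Be]{Be} Yu. Bespalov, Crossed modules and quantum groups in braided categories, Appl. Categ. Structures 5 (1997).

\bibitem[dBT]{dBT} J. de Boer, T. Tjin, The relation between quantum W algebras and Lie algebras, Comm. Math. Phys. 160 (1994).

\bibitem[BLV]{BLV} A. Brugui\`eres, S. Lack, A. Virelizier, Hopf monads on monoidal categories, Adv. Math. 227 (2011).

\bibitem[BK]{BK} J. Brundan, A. Kleshchev, Representations of shifted Yangians and finite W-algebras, Mem. Amer. Math. Soc. 196 (2008).

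\bibitem[CDN]{CDN} T. Creutzig, G. Dhillon, S. Nakatsuka, The Kazhdan--Lusztig category of W-algebras of simply-laced Lie algebras at irrational levels, arXiv:2603.04667.

\bibitem[CKM]{CKM} T. Creutzig, S. Kanade, R. McRae, Tensor categories for vertex operator superalgebra extensions, Mem. Amer. Math. Soc. 295 (2024).

\bibitem[CL]{CL} T. Creutzig, S. Lentner, Affine $\mathfrak{sl}_2$ at admissible levels and quantum $\mathfrak{sl}_{2|1}$, arXiv:2609.12895.

\bibitem[CLR]{CLR} T. Creutzig, S. Lentner, M. Rupert, An algebraic theory for logarithmic Kazhdan--Lusztig correspondences, arXiv:2306.11492.

\bibitem[CMSY]{CMSY} T. Creutzig, R. McRae, K. Shimizu, H. Yadav, Commutative algebras in Grothendieck--Verdier categories, rigidity, and vertex operator algebras, arXiv:2409.14618.

\bibitem[DK]{DK} A. De Sole, V. Kac, Finite vs affine W-algebras, Jpn. J. Math. 1 (2006).

\bibitem[DL]{DL} C. Dong, J. Lepowsky, Generalized vertex algebras and relative vertex operators, Progr. Math. 112, Birkh\"auser, 1993.

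\bibitem[FS]{FS} B. Feigin, A. Stoyanovsky, Quasi-particles models for the representations of Lie algebras and geometry of flag manifold, arXiv:hep-th/9308079.

\bibitem[Ge]{Ge} N. Genra, Screening operators and parabolic inductions for affine W-algebras, Adv. Math. 369 (2020).

\bibitem[HS]{HS} I. Heckenberger, H.-J. Schneider, Hopf algebras and root systems, Math. Surveys Monogr. 247, Amer. Math. Soc., 2020.

\bibitem[KW]{KW} V. Kac, M. Wakimoto, Quantum reduction and representation theory of superconformal algebras, Adv. Math. 185 (2004).

\bibitem[LW]{LW} R. Laugwitz, C. Walton, Braided commutative algebras over quantized enveloping algebras, Transform. Groups 26 (2021).

\bibitem[Le]{Le} S. Lentner, A conditional algebraic proof of the logarithmic Kazhdan--Lusztig correspondence, arXiv:2501.10735.

\bibitem[Li]{Li} H. Li, The physics superselection principle in vertex operator algebra theory, J. Algebra 196 (1997).

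\bibitem[McR]{McR} R. McRae, Deligne tensor products of categories of modules for vertex operator algebras, arXiv:2304.14023.

\bibitem[Na]{Na} W. Nahm, Quasi-rational fusion products, Internat. J. Modern Phys. B 8 (1994).

\end{thebibliography}

\end{document}
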